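\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{indentfirst}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{assumption}[lemma]{Assumption}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\eps}{\varepsilon}

\title{\huge Modular Canonical Divisors on Hilbert Modular Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\noindent\textbf{Abstract} Let $Y$ be the Hilbert modular surface attached to a real quadratic field of discriminant $D$ and a genus of ideals. A conjecture stated by van der Geer predicts that, unless $Y$ is rational, its canonical class is a nonnegative combination of resolution curves and Hirzebruch--Zagier curves $F_N$. We prove this for every field and every genus, using only $N\le D/5$. We deduce the minimal model of every non-rational $Y$, as conjectured by Hirzebruch, Van de Ven and Zagier, and we locate the $(-1)$-curves on all its covers of higher level.

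\tableofcontents

\section{Introduction}

\noindent\textbf{Motivation}:
Hilbert modular surfaces were placed in the Enriques--Kodaira classification in \cite{HV}, \cite{HZ} and \cite[Chapter VII]{vdG}. Eleven of them are rational. Each of the others has a unique minimal model, which the classification does not identify. The visible $(-1)$-curves are all modular curves, and contracting them together with some adjacent curves gives a surface $Y^0$. Hirzebruch, Van de Ven and Zagier conjectured that $Y^0$ is minimal.

The difficulty is to exclude $(-1)$-curves with no modular meaning. Such a curve lies in every effective canonical divisor, so one looks for a canonical divisor all of whose components are known. The existence of such a divisor, with rational coefficients, is Conjecture VII.7.13 of \cite{vdG}; see also \cite[Conjecture 2.9]{BGP}. We prove both conjectures.

\medskip
\noindent\textbf{Setting}:
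Let $F$ be a real quadratic field with discriminant $D$ and ring of integers $\OO$. For an ideal $\mathfrak a$, put $\Gamma=\SL(\OO\oplus\mathfrak a)$ and $X=\Gamma\backslash\HH^2$. Let $Y$ be the minimal resolution of the Baily--Borel compactification of $X$. It depends only on $D$ and the genus of $\mathfrak a$, and we write $Y(D)$ for the principal genus. A \emph{resolution curve} is a curve lying over a cusp or a quotient singularity. A \emph{modular curve} is a component of one of the Hirzebruch--Zagier curves $F_N$.

\begin{theorem}\label{canonical}
If $Y$ is not rational, then $K_Y$ is $\Q$-linearly equivalent to a nonnegative rational combination of resolution curves and curves $F_N$ with $N\le D/5$.
\end{theorem}

\begin{theorem}\label{minimal}
If $Y$ is not rational, then the morphism from $Y$ to its minimal model contracts exactly the following curves:
\begin{enumerate}
\item the components of $F_1,F_2,F_3,F_4$ and, if $3\mid D$, those of $F_9$;
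\item the curves resolving the quotient singularities on $F_1$ and the singularities of order $2$ on $F_2$ and $F_4$;
\item on $Y(105)$ only, the two curves resolving the quotient singularities on $F_9$.
\end{enumerate}
\end{theorem}

\medskip
\noindent\textbf{Remark} (\emph{about the history})
\begin{enumerate}
\item Van der Geer and Van de Ven \cite{GV} proved minimality for a number of individual surfaces by finding their canonical divisors.
\item The closest earlier results are those of Hermann \cite{He}, who used theta series for many $D\equiv1\pmod 8$, and Freitag \cite{Fr}, who used modular embeddings for $D\not\equiv1\pmod 8$. As summarized in \cite[\S2]{BGP}, they concern the genera of $\OO$ and $(\sqrt D)$. A discriminant with $t$ prime factors has $2^{t-1}$ genera, and we know of no earlier general result for the others.
\item Restricting a form with known zeros from a larger domain is the approach of Hermann and Freitag. The form we restrict is due to Scheithauer \cite{Sch} and Gritsenko--Wang \cite{GW}. Choosing an embedding by counting roots in its orthogonal complement is a technique of Gritsenko, Hulek and Sankaran \cite{GHS}. The contractibility of the curves in Theorem \ref{minimal} is classical \cite{HZ}, \cite[VII.4]{vdG}; we reprove it along the way.
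\end{enumerate}

\medskip
\noindent\textbf{Remark} (\emph{on the result})
\begin{enumerate}
\item Except on $Y(105)$ and $Y(120)$, we construct a cusp form of weight $2$ whose zeros are modular curves.
\item Burgos Gil and Pacetti \cite[Theorem 2.11]{BGP} derive minimality at suitable principal levels from the conjecture proved here. In Section \ref{level} we obtain the following unconditional statement, in which $\Gamma(\mathfrak n)$ is the principal congruence subgroup of level $\mathfrak n$.
\end{enumerate}

\begin{theorem}\label{covers}
Suppose that $Y$ is not rational. Let $\Gamma'\subseteq\Gamma$ have finite index, and let $Y'$ be the minimal resolution of the compactification of $\Gamma'\backslash\HH^2$.
\begin{enumerate}
\item $Y'$ has an effective pluricanonical divisor supported on resolution curves and preimages of modular curves.
\item Every $(-1)$-curve of $Y'$ lies over one of the curves in Theorem \ref{minimal}(1).
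\item $Y'$ is minimal if $\Gamma'\subseteq\Gamma(\mathfrak n)$, where $\mathfrak n$ is $(3)$, $(4)$, or a prime ideal not dividing $6$.
\end{enumerate}
\end{theorem}

\medskip
\noindent\textbf{Strategy of the proof}:
\begin{enumerate}
\item (\emph{Restriction}) The surface $X$ comes from a lattice $M$ of signature $(2,2)$. We embed $M$ in a lattice of signature $(6,2)$ carrying a Borcherds product of weight $2$. The restriction is always a cusp form. It is nonzero when a certain quaternary lattice of determinant $5D$ has no roots.
\item (\emph{Counting roots}) By Siegel's formula, the average number of roots in the relevant genus is less than $2$ for all but $23$ non-rational surfaces. Explicit lattices settle $21$ of these, and the last two are treated geometrically.
\item (\emph{Curves in the support}) It then suffices to test the canonical class on resolution curves and on $F_N$ with $N\le D/5$. This bound is strong enough to keep the other $F_N$ away from the curves being contracted.
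\end{enumerate}

\medskip
\noindent\textbf{Generalizations}:
We do not treat covers of the eleven rational surfaces, or quotients of $Y$ such as Humbert surfaces. The three further products of weight $2$ in \cite{DW} may be useful there.

\medskip
\noindent\textbf{Outline}:
Section \ref{surfaces} collects the geometry of $Y$ and states the existence theorem for cusp forms, which is proved in Section \ref{construction}. Section \ref{model} determines the minimal model and completes the proof of Theorem \ref{canonical}. Section \ref{level} treats higher level.

\section{Hilbert Modular Surfaces}\label{surfaces}

\subsection{Notations}

\begin{itemize}
\item A lattice has a quadratic form $Q$ and a bilinear form with $(x,x)=2Q(x)$. Determinants and duals refer to the bilinear form. A lattice is even if $Q$ is integral, and a \emph{root} is a vector with $Q=1$. The hyperbolic plane is $U$. Rescaling $Q$ by $c$ is written $J(c)$, and $J_p=J\otimes\Z_p$.
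\item We choose $\mathfrak a$ integral, with norm $A$ prime to $5D$. For $p\mid D$, let $D_p$ be the $p$-part of $D$ and $\chi_p$ the component of conductor $D_p$ of the character $(\frac D\cdot)$. The genus of $\mathfrak a$ is given by the signs $\eps_p=\chi_p(A)$, whose product is $1$.
\item The surfaces $Y(D)$ with $D=5,8,12,13,17,21,24,28,33,60$ are rational, as is the surface of non-principal genus with $D=12$ \cite[VII.3]{vdG}.
\end{itemize}

\begin{assumption}
From now on $Y$ is not rational. In particular $D\ge21$.
\end{assumption}

Since $Y$ has irregularity zero, its Kodaira dimension is nonnegative. Hence an irreducible curve of negative canonical degree, on $Y$ or on a smooth blow-down of $Y$, is a $(-1)$-curve.

\subsection{The orthogonal model}

We recall the standard description; see \cite[\S2.7]{Br} and \cite[Chapter V]{vdG}. Write $\nu'$ for the conjugate of $\nu\in F$, and put
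\[
M=\left\{\begin{pmatrix}a&\nu\\ \nu'&b\end{pmatrix}: a\in\Z,\ b\in A\Z,\ \nu\in\mathfrak a'\right\},\qquad Q=\frac{\det}{A}.
\]
Then $M=U\oplus(\mathfrak a',-\Nm/A)$ is even, of signature $(2,2)$ and determinant $D$. Its discriminant form $q_M$ has $p$-part isomorphic to $A\cdot\Nm/D$ on $\OO_p/\sqrt D\,\OO_p$. This form is anisotropic, so $M$ is a maximal even lattice. In particular $(e,M)=\Z$ for every primitive isotropic $e\in M$.

The group $\Gamma$ acts by $x\mapsto\gamma x\,{}^t\gamma'$. It is the group of units of norm one in the even Clifford algebra $C^+(M)=\mathrm{End}_\OO(\OO\oplus\mathfrak a)$, and it acts trivially on $M^\vee/M$. A point $z\in\HH^2$ gives the isotropic vector
\[
\xi(z)=\begin{pmatrix}z_1z_2&z_1\\ z_2&1\end{pmatrix}\in M\otimes\mathbb C,
\]
whose real and imaginary parts span a negative plane. If $\gamma$ has bottom row $(c,d)$, then $\gamma\cdot\xi(z)=(cz_1+d)(c'z_2+d')\,\xi(\gamma z)$.

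\subsection{Resolution curves}\label{resolution}

The following facts are in \cite[Chapters I--IV]{vdG}. They also hold for subgroups of finite index, with $\Lambda$ replaced by the corresponding sublattice.

\begin{itemize}
\item (Quotient singularities) As $D>12$, these have type $(2;1,1)$, $(3;1,1)$ or $(3;1,-1)$. They are resolved by one $(-2)$-curve, one $(-3)$-curve, or two $(-2)$-curves. For the first two types the stabilizer acts on the tangent space by scalars, and the resolution is the quotient of the blow-up.

\item (Cusps) A cusp is given by a primitive isotropic $e\in M$. Its translation lattice is $\Lambda=e^\perp/\Z e$, a fractional ideal. On its totally positive part $\Lambda^+$ we have
\[
n(\mu):=-Q(\mu)=[\Lambda:\OO\mu].
\]
The lattice points $\mu_k$ on the boundary of the convex hull of $\Lambda^+$ satisfy $\mu_{k-1}+\mu_{k+1}=b_k\mu_k$ with $b_k\ge2$. Modulo squares of units they index a cycle of curves $S_k$, and $K_Y\cdot S_k=b_k-2$. With $n_k=n(\mu_k)$,
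\begin{equation}\label{binary}
\begin{gathered}
n(x\mu_k+y\mu_{k+1})=n_kx^2+m_kxy+n_{k+1}y^2,\\
m_k=\sqrt{D+4n_kn_{k+1}}\ge5,\qquad m_{k-1}+m_k=2b_kn_k.
\end{gathered}
\end{equation}

\item (Branches at a cusp) A branch of a curve of $X$ at the cusp has a monodromy vector $\mu=x\mu_k+y\mu_{k+1}\in\Lambda^+$, with $x,y\ge0$. It meets the reduced cusp divisor $\partial$ with multiplicity $\psi(\mu)=x+y$. It passes through the \emph{corner} $S_k\cap S_{k+1}$ exactly when $xy>0$. By convexity,
\begin{equation}\label{psi}
\psi(\mu)=\min\{\ell(\mu):\ \ell\in\mathrm{Hom}(\Lambda,\Z),\ \ell>0\text{ on }\Lambda^+\}.
\end{equation}

\item (Canonical class) Let $\lambda$ be the rational class of modular forms of weight one, and $E$ the sum of the curves resolving points of type $(3;1,1)$. Then
\begin{equation}\label{K}
K_Y\equiv2\lambda-\partial-\tfrac13E.
\end{equation}
\end{itemize}

\subsection{Modular curves}

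For a primitive $v\in M^\vee$ with $Q(v)=N/D>0$, the set $H_v=\{z:(\xi(z),v)=0\}$ is the graph of an automorphism of $\HH$. We call $N$ the \emph{norm} of $H_v$. The curve $F_N\subset Y$ is the strict transform of the closure of the image of all $H_v$ of norm $N$.

If $F_N\ne\emptyset$, the description of $q_M$ gives $\chi_p(N)=\eps_p$ for all $p\mid D$ with $p\nmid N$. Since $\prod\eps_p=1$, we get:
\begin{equation}\label{principal}
\text{if one of $F_1,F_4,F_9$ is nonempty, then the genus is principal.}
\end{equation}

Let $C$ be the modular curve given by $v$, and $\Gamma_C$ the stabilizer of $H_v$. The lattice $T=M\cap v^\perp$ has determinant $2N$, so $\EE=C^+(T)$ is an order of reduced discriminant $N$ in an indefinite quaternion algebra. If $4N<D$, then $2v\notin M$, so no element of $\Gamma$ sends $v$ to $-v$. In this case $\Gamma_C$ is the group $\EE^1$ of units of norm one.

\begin{lemma}\label{branches}
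The branches of modular curves at a cusp are indexed, modulo squares of units, by pairs $(\mu,\zeta)$ with $\mu\in\Lambda^+$ primitive and $\zeta$ a root of unity. Put $n=n(\mu)$, let $f$ be the order of $\zeta$, and call $(n,f)$ the type of the branch.
\begin{enumerate}
\item The branch has monodromy vector $\mu$ and belongs to $F_N$ with $N=nf^2$. The branches with $\mu=\mu_k$ meet $S_k$ at distinct points.
\item If $4N<D$, then $\Gamma_C$ is conjugate to a subgroup of $\Gamma_0(n)$, with equality when $f=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $M=U\oplus\Lambda$ with $e\in U$. A primitive $v\in M^\vee$ orthogonal to $e$ is $fv_0+ce$, with $v_0\in\Lambda^\vee$ primitive and $\gcd(c,f)=1$. If $\mu$ generates $\Lambda\cap v_0^\perp$, then $Q(v_0)=n(\mu)/D$. On the torus $\Lambda\otimes\mathbb C^\times$, the image of $H_v$ is the locus where the character $v_0$ equals $\zeta=\exp(-2\pi ic/f)$. This proves (1).

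For (2), note that $(e,T)=f\Z$. Thus $T'=T+\Z e/f$ is even and isomorphic to $U\oplus\Z\mu$. Its even Clifford algebra is the Eichler order of level $n$ in $\mathrm M_2(\Q)$.
\end{proof}

\begin{lemma}\label{degree}
Suppose that $\Gamma_C\backslash H_v$ has genus $g$ and a total of $s$ elliptic points and cusps. Put $c=\sum(\psi(\mu)-1)$, summed over its cusps. Then
\[
K_Y\cdot C=4g-4+s-c.
\]
\end{lemma}

\begin{proof}
Write $s=s_2+s_3+s_\infty$ according to the order of the points. Forms of weight one restrict to forms of weight two on $H_v$, so
\begin{equation}\label{volume}
\lambda\cdot C=2g-2+\tfrac12s_2+\tfrac23s_3+s_\infty.
\end{equation}
A rotation about a point of $H_v$ preserves $H_v$ exactly when its derivative is scalar. Hence $E\cdot C=s_3$. Also $\partial\cdot C=s_\infty+c$. Now apply (\ref{K}).
\end{proof}

\begin{lemma}\label{crossing}
Suppose that distinct curves $H_v,H_w$ of norms $N,N'$ meet at $z$. Then
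\[
4NN'=x^2+dD
\]
for integers $x$ and $d\ge3$ with $d\equiv0,3\pmod4$. If $d=3$, then $z$ has type $(3;1,1)$.
\end{lemma}

\begin{proof}
The lattice $B=M\cap v^\perp\cap w^\perp$ is even, binary and negative definite, and $M^\vee\cap B^\perp$ has determinant $\det(B)/D$. If $\Z v+\Z w$ has index $j$ in the latter lattice, the formula holds with $x=D(v,w)$ and $d=j^2\det B$.

If $d=3$, then $B=A_2(-1)$. The Clifford product of its standard basis vectors is an element of $\Gamma$ of order $3$ modulo $\pm1$. It fixes $z$ and preserves $H_v$, so its derivative is scalar.
\end{proof}

\subsection{Statement of the Main Theorem}

Apart from two surfaces, all our results rest on the following theorem.

\begin{theorem}\label{main}
Suppose that $Y$ is neither $Y(105)$ nor $Y(120)$. Then $\Gamma$ has a nonzero cusp form of weight $2$ that vanishes only along curves $H_v$ of norm at most $D/5$. Moreover, Theorem \ref{canonical} holds for $Y$.
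\end{theorem}

\section{Construction of the canonical divisor}\label{construction}

\subsection{A Borcherds product of weight two}

Let $L=U\oplus U\oplus A_4^\vee(5)$. It is even of signature $(6,2)$, and $L^\vee/L\simeq(\Z/5)^3$. Let $\widetilde{\mathrm O}^+(L)$ be the group of isometries that act trivially on $L^\vee/L$ and preserve a component of the period domain. We use the following result \cite[Theorem 3.9]{GW}, with the sign of the quadratic form reversed.

\begin{theorem}[Scheithauer, Gritsenko--Wang]\label{Phi}
There is a holomorphic modular form $\Phi$ of weight $2$ and trivial character for $\widetilde{\mathrm O}^+(L)$ whose divisor is the reduced union of the hyperplanes $\sigma^\perp$ with $\sigma\in L^\vee$ and $Q(\sigma)=1/5$. It is the Gritsenko lift of a theta block of $q$-order one. In particular, its constant term vanishes at the cusp given by an isotropic basis vector of $U$.
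\end{theorem}

\begin{proposition}\label{restriction}
Suppose that $M$ embeds in $L$ so that no $\sigma\in L^\vee$ with $Q(\sigma)=1/5$ is orthogonal to $M$. Then the conclusions of Theorem \ref{main} hold for $Y$.
\end{proposition}

\begin{proof}
After composing with an isometry of $L$, we may assume that $\xi(\HH^2)$ lies in the component on which $\Phi$ is defined. Put $\phi(z)=\Phi(\xi(z))$. By hypothesis $\phi\ne0$.

Write $x_M\in M^\vee$ for the projection of $x\in L^\vee$. Extend $\gamma\in\Gamma$ by the identity on $M^\perp$. Then $\gamma x-x=\gamma x_M-x_M\in M$, so $\gamma\in\widetilde{\mathrm O}^+(L)$. Hence $\phi$ has weight $2$ for $\Gamma$.

A primitive isotropic $e\in M$ satisfies $(e,M)=\Z$, and therefore $(e,L)=\Z$. By Eichler's criterion \cite[Proposition 3.3]{GHS2}, all such isotropic vectors of $L$ are equivalent under $\widetilde{\mathrm O}^+(L)$. So $\Phi$ has no constant term at $e$, and $\phi$ is a cusp form.

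The zeros of $\phi$ are the curves $H_v$ for which some $\sigma$ with $Q(\sigma)=1/5$ has $\sigma_M=jv$, with $j\geq1$. As $M^\perp$ is positive definite, $Q(v)\le1/5$. The form $\phi\,dz_1\wedge dz_2$ extends holomorphically to $Y$ \cite[III.3]{vdG}, so its divisor consists of resolution curves and modular curves of norm at most $D/5$.

It remains to give all components of a given $F_N$ the same coefficient. The order of $\phi$ along $H_v$ is the number of $\sigma$ as above, and this depends only on $Q(v)$ and the class of $v$ in $M^\vee/M$. The group $\mathrm O(q_M)$ is transitive on the classes with a given value of $q_M$. Indeed, on the $p$-part the isometry $-1$ suffices, except when $D_p=4$, where one interchanges the two units of $\OO/2\OO$. Since $M$ splits $U$, the map $\mathrm O(M)\to\mathrm O(q_M)$ is onto \cite[Theorem 1.14.2]{Ni}. Precompose the embedding with a lift of each element of $\mathrm O(q_M)$, and average the resulting canonical divisors.
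\end{proof}

\subsection{Embeddings from quaternary lattices}

Let $\Sigma$ be the set of primes $p\ne5$ dividing $D$. For $p\in\Sigma$ and $\Delta\in\{D,5D\}$, let $P_\Delta$ be the form $x^2-(\Delta/4)y^2$ over $\Z_p$. Thus $M_p\simeq U\oplus P_D(-A)$.

Let $J$ be an even positive definite lattice of rank $4$ and determinant $5D$. For $p\in\Sigma$, the extension $\Q_p(\sqrt{5D})$ is ramified with discriminant $5D$. Hence $J_p$ is maximal and isotropic, and
\[
J_p\simeq U\oplus P_{5D}(c_p)
\]
for a unit $c_p$, unique up to norms. Put $\eps_p(J)=\chi_p(c_p)$. An even ternary $\Z_p$-lattice of determinant $2m$, with $m$ a unit, is isomorphic to $xy-mz^2$. Therefore
\begin{equation}\label{minor}
\eps_p(J)=\chi_p(-m)
\end{equation}
whenever $J$ has a ternary sublattice of determinant $2m$ with $p\nmid m$.

\begin{definition}
The lattice $J$ is \emph{admissible} if $\eps_p(J)=\eps_p$ for all $p\in\Sigma$ and one of the following holds.
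\begin{enumerate}
\item[\textup{(I)}] The $5$-part of $J^\vee/J$ is killed by $5$. This is automatic if $5\nmid D$.
\item[\textup{(II)}] We have $5\mid D$, and $J$ has a ternary sublattice of determinant $2m$ with $5\nmid m$ and $\chi_5(-m)=\eps_5$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{gluing}
If $J$ is admissible, then $M$ has an embedding in $L$ with $L^\vee\cap M^\perp\simeq J(1/5)$.
\end{lemma}

\begin{proof}
Give $W=J\otimes\Q$ the form $Q_J/5$. We define a lattice $L'\supset M$ in $(M\otimes\Q)\oplus W$ by its completions. For $p\nmid5D$, take $M_p\oplus J_p$.

For $p\in\Sigma$, the discriminant forms of $M_p$ and $J_p(1/5)$ are $AP_D/D$ and $-AP_{5D}/(25D)$, both on $\Z_p/(D/2)\oplus\Z_p/2$. Since $P_D\equiv P_{5D}\pmod D$, they are anti-isometric. Let $L'_p$ be the even unimodular lattice obtained by gluing along an anti-isometry.

For $p=5$ in case (I), take $L_5'=M_5\oplus5J_5^\vee$, where $J^\vee$ is the dual for $Q_J$. This lattice is even, with dual $M_5^\vee\oplus J_5$.

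In case (II), write $J_5=T\oplus\Z_5w$, where $T$ is unimodular for $Q_J$ and $Q_J(w)/5=D/(4m)$. Also write $M_5=M'\oplus\Z_5u$, where $M'$ is unimodular and $Q(u)=AD/4$. The condition $\chi_5(-m)=\chi_5(A)$ allows us to glue $\Z_5u$ and $\Z_5w$ to a unimodular plane $H$. Take $L_5'=M'\oplus H\oplus5T$.

In each case $L'$ is even of signature $(6,2)$, with $L'^\vee/L'\simeq(\Z/5)^3$ and $L'^\vee\cap W=J$. The two nondegenerate forms on $(\Z/5)^3$ have opposite Gauss sums, so Milgram's formula shows that $L'$ and $L$ have the same discriminant form. An indefinite even lattice whose rank exceeds the length of its discriminant group by at least two is unique in its genus \cite[Corollary 1.13.3]{Ni}. Hence $L'\simeq L$.
\end{proof}

\subsection{Existence of lattices without roots}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{restriction} and Lemma \ref{gluing}, we need an admissible lattice without roots. We find it in four steps.

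\medskip
\noindent\textbf{Step 1} (An admissible genus)
Let $q'$ be the prime-to-$5$ part of $q_M$. The conditions $\eps_p(J)=\eps_p$ say that the prime-to-$5$ discriminant form of $J$ is $-5q'$. The Gauss sum of $q_M$ is real because $M$ has signature $(2,2)$. That of its $5$-part is real because $5\equiv1\pmod4$. So the Gauss sum of $q'$ is real, and so is its Galois conjugate, the Gauss sum of $-5q'$.

Put $a=\mathrm{ord}_5(5D)\in\{1,2\}$. Both signs occur as normalized Gauss sums on $(\Z/5)^a$. Choose a form $q_5$ on this group such that $-5q'\oplus q_5$ has signature $4$ modulo $8$. Its length is at most $2$, so it is the discriminant form of an even positive definite lattice of rank $4$ \cite[Corollary 1.10.2]{Ni}. Every lattice $J$ in this genus is admissible of type (I).

\medskip
\noindent\textbf{Step 2} (Local densities)
By Siegel's formula \cite[\S6.8]{Ki}, the weighted average number of roots in this genus is
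\[
r=\frac{4\pi^2}{\sqrt{5D}}\prod_p\delta_p,
\]
where $\delta_p$ is the $p$-adic density of the solutions of $Q_J=1$. We claim that
\begin{equation}\label{densities}
\delta_p=\begin{cases}
1-\left(\frac{5D}p\right)p^{-2}&\text{if }p\nmid5D,\\[2pt]
1+\eps_p/D_p&\text{if }p\in\Sigma,\\[2pt]
4/5&\text{if }p=5\nmid D,\\[2pt]
1+\eps_5\chi_5(D/5)/5&\text{if }p=5\mid D.
\end{cases}
\end{equation}
The first line is the usual density of a unimodular quaternary form.

For $p\in\Sigma$, the equation $xy=t$ has density $(1-p^{-1})(1+\mathrm{ord}_p\,t)$. The unit values of $c_pP_{5D}$ have total measure $1-p^{-1}$ and are equidistributed in the coset $\chi_p=\eps_p$. So the set where $c_pP_{5D}\equiv1\pmod{p^j}$ has measure $p^{-j}$ if $p^j<D_p$, and $(1+\eps_p)p^{-j}$ otherwise. Summing over $j\ge0$ and multiplying by $1-p^{-1}$ gives the second line, including for $p=2$.

For $p=5$, Hensel's lemma reduces the count to the nondegenerate $\mathbb F_5$-space $J_5/5J_5^\vee$. By the proof of Lemma \ref{gluing}, this is the orthogonal complement of $M_5^\vee/M_5$ in
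\[
(L^\vee/L,\,5Q)\simeq A_4/5A_4^\vee\simeq(\mathbb F_5^3,\ xy+3z^2).
\]
If $5\nmid D$, it is the whole space, which represents $1$ twenty times. If $5\mid D$, it is the complement of a vector of value $AD/5$. This plane is hyperbolic when $\chi_5(AD/5)=-1$, and then represents $1$ four times. Otherwise it represents $1$ six times. This proves (\ref{densities}).

\medskip
\noindent\textbf{Step 3} (The estimate)
Since $\prod_{p\ge7}(1+p^{-2})=135/(13\pi^2)$, we have
\begin{equation}\label{bound}
r\le r^+:=\frac{540}{13\sqrt{5D}}\ \delta_2\delta_3\delta_5\prod_{p\mid D,\ p\ge7}\frac{p^2+\eps_pp}{p^2+1}.
\end{equation}
Roots come in pairs, so some lattice of the genus has no roots if $r^+<2$.

Let $j$ be the number of primes $p\ge7$ dividing $D$. We have $\delta_2\delta_3\delta_5\le2$, and each factor of the product is at most $28/25$. Thus $r^+<2$ whenever $\sqrt D>18.58\,(28/25)^j$. This holds if $j\ge3$, because then $D\ge1001\cdot17^{j-3}$. It also holds if $j\le2$ and $D>544$. If $5\nmid D$, the constant $18.58$ improves to $12.39$, and $D>242$ suffices.

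For the remaining $D$, we evaluate the rational number $(r^+)^2$ from (\ref{densities}) and (\ref{bound}). The non-rational surfaces with $r^+\ge2$ are $Y(105)$, $Y(120)$ and the $21$ surfaces in the table below. (The largest value below $2$ is about $1.97$, for the non-principal genus with $D=28$.)

\medskip
\noindent\textbf{Step 4} (Explicit lattices)
Each row of the table gives a lattice $J$ with a tridiagonal Gram matrix. A dash denotes the principal genus.
\[
\begin{array}{r|c|l|l|r}
D&\{p:\eps_p=-1\}&\text{diagonal }\alpha_i&\text{off-diagonal }\beta_i&m\\ \hline
37&-&4,4,4,10&1,1,5&28\\
40&-&4,4,10,4&1,5,0&25\\
41&-&4,4,6,110&1,2,23&37\\
44&-&4,4,6,20&1,1,10&43\\
56&-&4,6,18,412&1,9,40&45\\
57&-&4,6,10,42&1,5,15&65\\
65&-&4,4,10,14&1,5,5&25\\
73&-&4,4,6,10&1,2,5&37\\
76&-&4,4,10,10&1,2,8&67\\
88&-&4,4,18,4&1,5,4&85\\
97&-&4,4,6,10&1,1,5&43\\
129&-&4,6,10,638&1,1,79&113\\
145&-&4,4,10,22&1,5,5&25\\
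156&-&4,6,22,188&1,7,50&155\\
220&-&8,8,10,66&3,5,20&175\\
345&-&4,6,10,230&1,5,35&65\\ \hline
40&2,5&4,4,6,10&1,2,6&37\\
60&3,5&4,4,6,60&1,1,18&43\\
60&2,5&4,6,22,350&1,10,40&53\\
65&5,13&4,4,6,50&1,2,15&37\\
105&5,7&4,6,22,302&1,10,37&53
\end{array}
\]
The leading principal minors satisfy $\Delta_0=1$, $\Delta_1=\alpha_1$ and $\Delta_{i+1}=\alpha_{i+1}\Delta_i-\beta_i^2\Delta_{i-1}$. In every row,
\[
\Delta_3=2m,\qquad\Delta_4=5D,\qquad\Delta_{i+1}>2\Delta_i\quad(0\le i\le3).
\]
So every Gram--Schmidt vector has square length greater than $2$. Hence $J$ is positive definite and has no roots.

In every row $\chi_p(-m)=\eps_p$ for all $p\in\Sigma$, so (\ref{minor}) gives the required signs. In the five principal rows with $5\mid D$, the matrix has rank $2$ modulo $5$, so (I) holds. In the last five rows $\chi_5(-m)=-1=\eps_5$, so (II) holds. Thus each $J$ is admissible.
\end{proof}

\section{The minimal model}\label{model}

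\subsection{Triangle curves}

Call a component of $F_N$ a \emph{triangle curve} if $N\le4$, or if $N=9$ and $3\mid D$. In the second case (\ref{principal}) and non-rationality give $D\ge57$. So every triangle curve has $N\le D/5$.

We will use that a binary form of fundamental discriminant divisible by $p$ does not primitively represent a multiple of $p^2$. In particular, all cusps of triangle curves have $n\le4$.

\begin{lemma}\label{triangle}
Let $C$ be a component of $F_N$ with $N\le D/5$. Then $\Gamma_C$ is a triangle group if and only if $C$ is a triangle curve. Its signature is $(2,3,\infty)$ exactly when $N=1$. If $N=f^2$ with $f\in\{2,3\}$ dividing $D$, its signature is $(f,\infty,\infty)$.
\end{lemma}

\begin{proof}
For $t_1,t_2\in T$, the element $t_1t_2\in\EE$ has trace $(t_1,t_2)$ and norm $Q(t_1)Q(t_2)$. Its discriminant is therefore that of the binary form on $\Z t_1+\Z t_2$.

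Let $C$ be a triangle curve. As $N$ has at most one prime factor, the algebra $\EE\otimes\Q$ is split, and $C$ has a cusp of some type $(n,f)$. If $f=1$, then $\Gamma_C=\Gamma_0(N)$ with $N\le4$, a triangle group. Otherwise $n=1$ and $f\in\{2,3\}$. Choose a basis $t_1,t_2,t_3$ of the lattice $T'$ of Lemma \ref{branches} such that $t_1,t_2,ft_3$ is a basis of $T$. Then
\[
\EE=\Z[t_1t_2]+f\,\mathrm M_2(\Z).
\]
For $f=2$, the group $\Gamma_C$ lies between the principal congruence subgroup $\Gamma_\Q(2)$ of $\SL_2(\Z)$ and $\SL_2(\Z)$, so it is a triangle group. If $f\mid D$, the discriminant of $t_1t_2$ is divisible by $f$. Otherwise $t_1,t_2$ would span a unimodular summand of $M_f$ whose complement primitively represents a multiple of $f^2$. So $t_1t_2$ is a scalar plus a nonzero nilpotent modulo $f$, and $\Gamma_C$ is conjugate to $\Gamma_0(f)$.

Conversely, suppose that $\Gamma_C$ is a triangle group. Its elliptic points have order $2$ or $3$, and a triangle group is determined up to conjugacy by its signature. The possibilities, with the reduced discriminant of the order spanned by the group, are as follows.
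\[
\begin{array}{c|ccccc}
\text{signature}&(2,3,\infty)&(3,3,\infty)&(2,\infty,\infty)&(3,\infty,\infty)&(\infty,\infty,\infty)\\ \hline
\text{group}&\SL_2(\Z)&\text{index }2&\Gamma_0(2)&\Gamma_0(3)&\Gamma_\Q(2)\\
\text{discriminant}&1&4&4&9&16
\end{array}
\]
This order lies in $\EE$, so $N$ divides the number in the last row.

If $N=9$, then $\EE$ is spanned by $\Gamma_0(3)$, and all its elements have discriminant divisible by $3$. So the form on $T/3T$ has rank at most one, which forces $3\mid D$.

Suppose that $N$ is $8$ or $16$. In terms of matrix units, $\EE$ contains $\EE_0=\langle1,2e_{12},2e_{21},4e_{11}\rangle$ with index at most $2$. An element $x\in\EE$ has $2x\in\EE_0$ and integral determinant, so it is an integral matrix whose diagonal entries have the same parity. If its upper right entry were odd, then $x$ and $x\cdot2e_{21}$ would give distinct nonzero classes in $\EE/\EE_0$. The lower left entry is treated likewise. Thus $\EE\subseteq\Z+2\mathrm M_2(\Z)$, and all discriminants in $\EE$ are $0$ or $4$ modulo $16$.

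In particular the bilinear form vanishes on the hyperplane $T/2T$ of $M/2M$. Hence $D$ is even and $T/2T$ contains the radical. Writing $M_2=U\oplus P_D(-A)$, we find $t_1,t_2\in T$ congruent modulo $2U$ to a basis of the second summand. The discriminant of $t_1t_2$ is then congruent to $D$ modulo $16$. This is impossible, because $D\equiv8$ or $12\pmod{16}$.
\end{proof}

\begin{proposition}\label{exceptional}
A component $C$ of $F_N$ with $N\le D/5$ is a $(-1)$-curve on $Y$ if and only if it is a triangle curve.
\end{proposition}

\begin{proof}
By (\ref{binary}), a branch through a corner, with $\mu=x\mu_k+y\mu_{k+1}$, satisfies
\begin{equation}\label{corner}
n\ge2+\sqrt{D+4}\ge7,\qquad\psi(\mu)-1\le xy<n/\sqrt D.
\end{equation}
So a triangle curve avoids the corners, and Lemmas \ref{degree} and \ref{triangle} give $K_Y\cdot C=-1$.

Conversely, a $(-1)$-curve has $g=0$ and $c=s-3$. By Lemma \ref{triangle} it suffices to show that $c=0$. Suppose that a branch of type $(n,f)$ passes through a corner. From (\ref{corner}) and $D\ge5nf^2$ we get $n\ge5f^2+4$. By Lemma \ref{branches}, the curve $X_0(n)$ has genus zero. Hence
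\[
n\in\{9,10,12,13,16,18,25\},
\]
and $f=1$ unless $(n,f)=(25,2)$. When $x=y=1$, formula (\ref{binary}) gives
\begin{equation}\label{oneone}
D=(n-a-b)^2-4ab,\qquad a=n_k,\quad b=n_{k+1}.
\end{equation}
If $(n,f)=(25,2)$, then $D\ge500$. So $x=y=1$ and $D=525$, which is not fundamental.

Thus every branch of $C$ through a corner has $f=1$, and $\Gamma_C=\Gamma_0(N)$. A cusp of $X_0(N)$ with denominator $t\mid N$ has $f=\gcd(t,N/t)$. Each cusp with $f=1$ contributes less than $\sqrt{N/5}$ to $c$. We obtain:
\[
\begin{array}{c|ccccccc}
N&9&10&12&13&16&18&25\\ \hline
s-3&1&3&3&3&3&5&5\\
\text{cusps with }f=1&2&4&4&2&2&4&2\\
\text{upper bound for }c&2&4&4&2&2&4&4
\end{array}
\]
This leaves $N=9,10,12$, with $x=y=1$. The solutions of (\ref{oneone}) with $D\ge5N$ and $a\le b$ are
\[
(N,a,b,D)=(9,1,1,45),\quad(10,1,1,60),\quad(12,1,1,96),\quad(12,1,2,73).
\]
The discriminants $45$ and $96$ are not fundamental. For $D=60$, the equality $a=1$ gives $F_1\ne\emptyset$, so $Y=Y(60)$ is rational.

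The field of discriminant $73$ has class number one and a unit of norm $-1$. So there is just one cusp curve with $n_k=1$, and just two corners on it. The smooth curve $C$ passes through each at most once. Then $c\le2<s-3$, a contradiction.
\end{proof}

\begin{lemma}\label{disjoint}
Let $H_v$ lie over a triangle curve, and let $H_w\ne H_v$ have norm at most $D/5$. If they meet at $z$, then $H_v$ has norm $4$ or $9$, and $z$ has type $(3;1,1)$. If $H_w$ also lies over a triangle curve, then both norms are $9$ and $Y=Y(105)$.
\end{lemma}

\begin{proof}
Let $N,N'$ be the norms of $H_v,H_w$. Lemma \ref{crossing} gives $3\le d\le4N/5$. If $N\le4$, then $N=4$ and $d=3$. If $N=9$, then $36N'=x^2+dD$ and $3\,\|\,D$ give $3\mid d$. As $d\le7$ and $d\equiv0,3\pmod4$, again $d=3$.

If both curves lie over triangle curves, then $N,N'\in\{4,9\}$ by symmetry. The genus is principal by (\ref{principal}), so $D\ge29$, and $D\ge57$ if one norm is $9$. The inequality $3D\le4NN'$ now forces $N=N'=9$. Then $D=108-x^2/3$ is $108$, $105$, $96$, $81$ or $60$. Only $105$ is the discriminant of a non-rational $Y(D)$.
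\end{proof}

In particular, no triangle curve passes through a point of type $(3;1,-1)$: the rotation about that point would produce a second branch.

\subsection{Contraction of the triangle curves}

\begin{proof}[Proof of Theorems \ref{canonical} and \ref{minimal}]
We proceed in four steps.

\medskip
\noindent\textbf{Step 1} (The surface $Y^0$)
Assume that $Y\ne Y(105)$. Attach to each triangle curve $C$ the resolution curves of its elliptic points. By Lemmas \ref{branches} and \ref{disjoint}, these configurations are disjoint, and each attached curve meets $C$ once, transversally.

Contract $C$. If a $(-2)$-curve $E_2$ is attached, contract it next. If $C\subseteq F_1$, then contract the attached $(-3)$-curve $E_3$ as well. We obtain a morphism $\pi:Y\to Y^0$ to a smooth surface, with $K_Y=\pi^*K_{Y^0}+R$. The configuration of $C$ contributes to $R$ the divisor
\begin{equation}\label{R}
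\begin{cases}
4C+2E_2+E_3&\text{in signature }(2,3,\infty),\\
2C+E_2&\text{in signature }(2,\infty,\infty),\\
C&\text{otherwise.}
\end{cases}
\end{equation}

\medskip
\noindent\textbf{Step 2} (No further contraction)
Assume also that $Y\ne Y(120)$. Suppose that $Z\subset Y$ is the strict transform of a $(-1)$-curve of $Y^0$, so that
\begin{equation}\label{negative}
K_Y\cdot Z-R\cdot Z=-1.
\end{equation}
The curve $Z$ lies in every effective canonical divisor. By Theorem \ref{main}, there are three cases.

\textbf{Case 1}: $Z$ is a modular curve of norm at most $D/5$. By Lemma \ref{disjoint}, its image in $X$ meets triangle curves only at points of type $(3;1,1)$ outside $F_1$. The resolution separates the branches there, and its exceptional curve does not occur in $R$. At the cusps, $Z$ is disjoint from the triangle curves by Lemma \ref{branches}, since these avoid the corners. Thus $R\cdot Z=0$, and $Z$ is a triangle curve by Proposition \ref{exceptional}. This is impossible, since $\pi$ does not contract $Z$.

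\textbf{Case 2}: $Z$ lies over a quotient singularity. If it is disjoint from $R$, the left side of (\ref{negative}) is nonnegative. Otherwise $Z$ is a $(-3)$-curve attached to a single triangle curve, which has coefficient $1$ in $R$. The left side is then zero.

\textbf{Case 3}: $Z=S_k$ is a cusp curve. It must meet a triangle curve, so $n_k\le4$. If $n_k=1$, it meets a component $C$ of $F_1$. The maximal ideal of the point $\pi(C)$ pulls back to the ideal of $2C+E_2+E_3$, so $\pi(Z)$ is singular, a contradiction.

If $2\le n_k\le4$, the only triangle branch on $Z$ is the one of type $(n_k,1)$. From (\ref{R}) and (\ref{negative}) we get
\[
(n_k,b_k)=(2,3),\quad(3,2)\quad\text{or}\quad(4,2).
\]
By (\ref{binary}), one neighbour of $S_k$, say $S_{k+1}$, satisfies $D=m_k^2-4n_kn_{k+1}$ with $m_k\le b_kn_k$. For fundamental $D\ge21$ this gives $D=28$, $24$ or $33$ respectively, always with $n_{k+1}=1$. Then the genus is principal and $Y$ is rational.

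Hence $Y^0$ is minimal. Both theorems now hold except possibly for $Y(120)$ and $Y(105)$. For these we use the following invariants \cite{HZ}, where $a_3^+$ counts the points of type $(3;1,1)$ and $K_Y^2=4\zeta_F(-1)-\sum(b_k-2)-a_3^+/3$. Each surface has two cusps, with the same cycle.
\[
\begin{array}{c|c|c|c|c|c}
D&\zeta_F(-1)&(b_k)&(n_k)&a_3^+&K_Y^2\\ \hline
120&17/3&(12,2,12,2)&(1,6,1,6)&8&-20\\
105&6&(11,3,3,11,3,3)&(1,4,4,1,4,4)&6&-22
\end{array}
\]
In both cases there are four cusp curves with $n_k=1$. By Lemmas \ref{branches} and \ref{triangle}, each of $F_1$ and $F_9$ has four components.

\medskip
\noindent\textbf{Step 3} (The surface $Y(120)$)
Here $F_4$ has four branches at the cusps, hence two components, each of signature $(2,\infty,\infty)$. So $\pi$ contracts $12+4+4=20$ curves, and $K_{Y^0}^2=0$.

Let $B_1,\dots,B_4$ be the four disjoint $(-2)$-curves with $n_k=6$. Each carries one branch of $F_6$, and there are no other such branches. By Witt's theorem all components of $F_6$ have the same quaternion algebra, so they all have cusps. As $X_0(6)$ has four cusps, $F_6$ is irreducible. It is smooth by Lemma \ref{crossing}, and it is a $(-2)$-curve by Lemma \ref{degree}. The divisor
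\[
G=2F_6+B_1+B_2+B_3+B_4
\]
is therefore nef, with $G^2=K_Y\cdot G=0$.

Let $P$ be the pullback of the canonical class of the minimal model. Since $P$ is nef and $K_Y-P$ is effective, $P\cdot G=0$. The Hodge index theorem gives $P\equiv tG$ with $t\in\Q_{\ge0}$. Thus $P^2=0$, and $Y^0$ is minimal. As $Y$ has irregularity zero, $K_Y$ is $\Q$-linearly equivalent to $tG+R$, which has the required form.

\medskip
\noindent\textbf{Step 4} (The surface $Y(105)$)
This is a blown-up K3 surface \cite{HZ}, so exactly $22$ curves are contracted. The configurations of $F_1$ provide twelve. The eight cusp curves with $n_k=4$ give four components of $F_4$, each a copy of $X_0(4)$. The components of $F_9$ provide four more.

Four of the six points of type $(3;1,1)$ lie on $F_1$. By Lemma \ref{disjoint}, each component of $F_9$ passes through one of the other two. A $(-3)$-curve cannot meet three disjoint $(-1)$-curves, since its image would have canonical degree at most $-2$. So each of these two $(-3)$-curves meets exactly two components of $F_9$, and can be contracted after them.

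This accounts for all $22$ curves. They support the canonical divisor of $Y$, in which $F_1$, $F_4$ and $F_9$ have coefficients $4$, $1$ and $2$.
\end{proof}

\section{Surfaces of higher level}\label{level}

We compare canonical degrees in a covering. Let $\Gamma''\subseteq\Gamma'$ be subgroups of finite index in $\Gamma$, with surfaces $Y''$ and $Y'$.

\begin{lemma}\label{comparison}
Let $C''\subset Y''$ be an irreducible curve other than a resolution curve. If it maps with degree $d$ onto $C'\subset Y'$, then $K_{Y''}\cdot C''\ge d\,(K_{Y'}\cdot C')$.
\end{lemma}

\begin{proof}
We compare the three terms of (\ref{K}). The degree of $\lambda$ is multiplied by $d$. At a point of type $(3;1,1)$ upstairs the covering is a local isomorphism, so $E''\cdot C''\le d\,(E'\cdot C')$.

Suppose that a branch of $C''$ at a cusp has ramification index $w$ over a branch with monodromy vector $\mu$. Its own monodromy vector is $w\mu$. The translation lattice upstairs is smaller, so (\ref{psi}) gives $\psi''(w\mu)\le w\psi'(\mu)$. Summing over the branches gives $\partial''\cdot C''\le d\,(\partial'\cdot C')$.
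\end{proof}

\begin{proof}[Proof of Theorem \ref{covers}]
The map $\Gamma'\backslash\HH^2\to X$ is unramified in codimension one. Pulling back a pluricanonical form given by Theorem \ref{canonical} proves (1).

Resolution curves have nonnegative canonical degree. So Lemma \ref{comparison} shows that a $(-1)$-curve of $Y'$ lies over a $(-1)$-curve of $Y$. The latter is a triangle curve by Theorem \ref{minimal}, which proves (2).

For (3), Lemma \ref{comparison} reduces us to $\Gamma'=\Gamma(\mathfrak n)$, which acts freely on $\HH^2$. Let $C'$ map with degree $d$ onto a triangle curve $C$, and write $\mathfrak n\cap\Z=w\Z$ with $w>0$. At each cusp the new translation lattice is $\mathfrak n\Lambda$. Each monodromy vector $\mu$ of $C$ is primitive with $n(\mu)\le4$, so it has order $w$ in $\Lambda/\mathfrak n\Lambda$. If $C$ has $s_\infty$ cusps, then $C'$ has $ds_\infty/w$ cusps, and
\[
K_{Y'}\cdot C'=\sum_{\text{cusps of }C'}\bigl(\theta w-\psi'(w\mu)\bigr),\qquad\theta=\frac{2\,(\lambda\cdot C)}{s_\infty}.
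\]
By (\ref{volume}) and Lemma \ref{triangle}, there are three possibilities:
\[
\theta=\tfrac13\text{ and }n(\mu)=1,\qquad\theta=\tfrac12\text{ and }n(\mu)\le2,\qquad\theta=\tfrac23\text{ and }n(\mu)\le4.
\]
It suffices to show that $t=\psi'(w\mu)$ is at most $\theta w$.

If $\mathfrak n=w\OO$, then $t=\psi(\mu)=1$ and $w\ge3$, as required. Otherwise $\mathfrak n$ is a prime ideal of norm $w\ge5$. The vector $w\mu$ is primitive in $\mathfrak n\Lambda$, and $[\mathfrak n\Lambda:\OO w\mu]=w\,n(\mu)$. Applying (\ref{binary}) to $\mathfrak n\Lambda$, with $x+y=t$ and $xy\ge t-1$, gives
\[
w\,n(\mu)\ge t^2+3t-3.
\]
If $t>\theta w$, the left side is at most $3t-1$, $4t-2$ or $6t-2$ in the three cases. Then $t\le1$, $t\le1$ or $t\le3$ respectively, and each contradicts $t>5\theta$. Hence $K_{Y'}\cdot C'\ge0$, and $Y'$ is minimal.
\end{proof}

\end{document}
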